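\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\per}{\mathrm{per}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Anderson transition on groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

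\begin{abstract}
We prove that every finitely generated group of exponential growth, amenable or not, has a Cayley graph on which the Anderson model undergoes a transition from continuous to pure point spectrum. On these graphs, of large degree $k$, continuous spectrum occurs at disorder as large as $k^{1-\varepsilon}$, whereas the spectrum is known to be pure point beyond $4k\ln k$.
For the Lamplighter groups $\ZZ_m\wr\ZZ$ we also treat the Diestel--Leader Cayley graph, whose Laplacian has a basis of finitely supported eigenfunctions. There every sufficiently weak disorder creates continuous spectrum. The continuous part of the integrated density of states survives in the limit of vanishing disorder, and it has the same stretched exponent $1/2$ at low energies as the integrated density of states of the periodic operator.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{integrated density of states} (IDS) of a random operator records how many states per site lie below a given energy. Near a fluctuation boundary it has a \emph{Lifshitz tail}, and this sparseness of states is the usual starting point for a proof of \emph{Anderson localisation}. For amenable Cayley graphs such tails were established by Antunovi\'c and Veseli\'c \cite{AV}, who compared them with the \emph{van Hove asymptotics} of the periodic Laplacian. Their main example beyond polynomial growth is the Lamplighter group.

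The IDS does not say whether the states are localised or extended. Since \cite{An}, the central question about such operators has been whether both possibilities occur, that is, whether there is an \emph{Anderson transition}. One half of the answer does not depend on the geometry: on every graph of bounded degree the spectrum is pure point at large disorder \cite{AM}. The other half, the existence of continuous spectrum at positive disorder, has been proved for particular geometries. These include regular trees \cite{Kl,ASW,AW13}, Bethe strips \cite{Sh}, the hyperbolic square lattice for suitable potentials \cite{BO}, and, in a recent preprint, $\ZZ^d$ with $d\ge3$ \cite{OA}. For general graphs Aizenman and Warzel \cite{AW16} gave a sufficient condition in terms of tunnelling amplitudes, with hypotheses that have to be verified model by model.

In this paper we show that exponential growth of a group is enough to produce a transition on a suitable Cayley graph. No algebraic assumption is made. In particular the result covers all solvable groups which are not virtually nilpotent.

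We then consider the Cayley graph of the Lamplighter group on which the Laplacian is explicitly diagonalisable \cite{GZ,DS,BW}. Here the periodic operator has no continuous spectrum at all, so there is nothing whose stability one could try to prove. We show that weak disorder \emph{creates} continuous spectrum. This effect was observed numerically on Euclidean lattices with flat bands and is called an \emph{inverse Anderson transition} \cite{GNM,CKAF}. It is exactly solvable for certain correlated potentials \cite{Lo}. We do not know of an earlier proof for independent potentials on any graph.

Our strategy belongs to the method of resonant delocalisation of \cite{AW13,AW16}. If tunnelling amplitudes decay more slowly than the volume grows, there are too many resonant sites for the Green function to be square summable. Two observations allow us to use this without a tree structure. Averaging over a single potential value makes the Green function almost supermultiplicative on any graph, and the resonances can be counted by a first moment. The problem then reduces to a lower bound on finitely many matrix elements of the resolvent at non-real energies. The comparison of a supermultiplicative two-point function with exponential growth is reminiscent of Hutchcroft's argument in percolation theory \cite{Hu}.

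The theorems are stated in Section~\ref{s-results}. Section~\ref{s-green} collects bounds on Green functions. In Section~\ref{s-abstract} we derive an abstract upper bound on the set of localised energies and an abstract lower bound on the density of states. These are applied to general groups of exponential growth in Section~\ref{s-exponential} and to Lamplighter groups in Section~\ref{s-lamplighter}. The final section concerns related models and the limits of the method.

\section{Definitions and results}\label{s-results}

Let $\Gamma$ be an infinite group with unit element $\iota$, and let $S\not\ni\iota$ be a finite symmetric generating set with $k=|S|$ elements. The adjacency operator of the Cayley graph acts on $\ell^2(\Gamma)$ by $(A\phi)(x)=\sum_{s\in S}\phi(xs)$. The Laplacian is $H_0=k-A$.

\begin{definition}
Let $V_x$, $x\in\Gamma$, be independent and uniformly distributed on $[-1,1]$, and let $V$ be the corresponding multiplication operator. The \emph{Anderson model} with disorder $\lambda>0$ is
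\[
H_\lambda=H_0+\lambda V .
\]
It is called \emph{delocalised} on a non-random Borel set $\cE\subset\RR$ if, almost surely, $H_\lambda$ has no eigenvalue in $\cE$ and $1_\cE(H_\lambda)\ne0$.
\end{definition}

Thus a delocalised operator has a non-trivial continuous spectral subspace. Denote the projection onto this subspace by $\Pi^c_\lambda$. The IDS and the contribution of the continuous spectrum to it are
\[
N_\lambda(E)=\EE\la\delta_\iota,1_{(-\infty,E]}(H_\lambda)\delta_\iota\ra,\qquad
N^c_\lambda(E)=\EE\la\delta_\iota,\Pi^c_\lambda1_{(-\infty,E]}(H_\lambda)\delta_\iota\ra .
\]
We write $dN_\lambda$ and $dN^c_\lambda$ for the associated measures and $N_\per$ for the IDS of $H_0$. By Wegner's estimate \cite{We}, $dN_\lambda$ has a bounded density $n_\lambda$.

For a finite set $F\subset\Gamma\setminus\{\iota\}$, not necessarily symmetric, put
\[
\gr(F)=\lim_{n\to\infty}\big|(F\cup\{\iota\})^n\big|^{1/n}.
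\]
The group has \emph{exponential growth} if $\gr(S)>1$. This property does not depend on $S$.

\begin{theorem}\label{t-exponential}
Let $\Gamma$ be a finitely generated group of exponential growth and $0<\varepsilon<1/5$. Then $\Gamma$ has Cayley graphs of arbitrarily large degree $k$ with the following properties.
\begin{enumerate}[\rm(a)]
\item For every $\lambda\in[k^{4/5},k^{1-\varepsilon}]$ the operator $H_\lambda$ is delocalised on a set of positive Lebesgue measure.
\item For every $\lambda\ge4k\ln k$ the spectrum of $H_\lambda$ is almost surely pure point.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (b) is the known large disorder theorem. It shows that the exponent $1-\varepsilon$ in (a) is essentially optimal. The generating sets are obtained by keeping a random half of a large ball. The freedom to choose the generators is used in the same spirit as in the theorem of Pak and Smirnova-Nagnibeda on non-uniqueness in percolation \cite{PSN}.
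\end{remark}

Next we fix the graph and let the disorder tend to zero. For $m\ge2$ the Lamplighter group $\ZZ_m\wr\ZZ$ consists of the pairs $(\varphi,x)$, with $x\in\ZZ$ and $\varphi\colon\ZZ\to\ZZ_m$ finitely supported. The product is $(\varphi,x)(\varphi',x')=(\varphi+\varphi'(\cdot-x),x+x')$. We use the generators
\begin{equation}\label{e-generators}
S=\{(l\delta_1,1): l\in\ZZ_m\}\cup\{(l\delta_0,-1): l\in\ZZ_m\}.
\end{equation}
The Cayley graph is the Diestel--Leader graph, a horocyclic product of two trees. By \cite{GZ,DS,BW} the spectrum of $H_0$ is $[0,4m]$, and there is a basis of finitely supported eigenfunctions. The eigenvalues are indexed by the reduced fractions $j/q\in(0,1)$. They and the corresponding jumps of $N_\per$ are
\[
E_{j/q}=2m\Big(1-\cos\frac{\pi j}{q}\Big),\qquad \nu_q=\frac{(m-1)^2}{m^q-1}.
\]
First order perturbation theory suggests that disorder broadens $E_{j/q}$ into a band of width about $\lambda\sqrt{\nu_q}$. Most energies in this band turn out to be delocalised.

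\begin{theorem}\label{t-lamplighter}
There are absolute constants $C$ and $q_0$ such that the following holds on $\ZZ_m\wr\ZZ$ with the generators \eqref{e-generators}. Let $j/q\in(0,1)$ be a reduced fraction with $q\ge q_0$. For every sufficiently small $\lambda>0$ the interval
\[
J=\big[E_{j/q}-\lambda\sqrt{\nu_q},\,E_{j/q}+\lambda\sqrt{\nu_q}\,\big]
\]
contains a Borel set $\cE$ on which $H_\lambda$ is delocalised, and
\[
|\cE|\ge\Big(1-\frac Cq\Big)|J|,\qquad dN^c_\lambda(\cE)\ge e^{-Cm^2q}.
\]
\end{theorem}

The last bound does not depend on $\lambda$, although there is no continuous spectrum at $\lambda=0$. This leads to the following comparison with the periodic operator.

\begin{theorem}\label{t-vanHove}
On the same graph, every open interval $I$ which meets $[0,4m]$ satisfies
$\liminf_{\lambda\searrow0}dN^c_\lambda(I)>0$.
Moreover, there are $a_-,a_+>0$, depending only on $m$, such that for all small $E>0$
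\[
e^{-a_-E^{-1/2}}\le\liminf_{\lambda\searrow0}N^c_\lambda(E)\le\limsup_{\lambda\searrow0}N^c_\lambda(E)\le N_\per(E)\le e^{-a_+E^{-1/2}} .
\]
\end{theorem}

\begin{remark}
We do not decide whether the continuous spectrum in these theorems is absolutely continuous, and we do not show that the sets $\cE$ contain intervals.
\end{remark}

\section{Bounds on Green functions}\label{s-green}

In this section and the next one the Cayley graph and $\lambda>0$ are arbitrary. We work with the rescaled Green function
\[
g(x,y;z)=\lambda\la\delta_x,(H_\lambda-z)^{-1}\delta_y\ra=\lambda\int\frac{\mu_{xy}(ds)}{s-z},\qquad z\in\CC_+ .
\]
The measures $\mu_{xy}=\mu_{yx}$ are real, and $|\mu_{xy}|\le(\mu_{xx}+\mu_{yy})/2$. A real argument $E$ denotes the limit along $z=E+i\eta$, $\eta\searrow0$, which exists for almost every $E$. We put $\ln^\pm t=\max(\pm\ln t,0)$.

To pass from complex to real energies we use harmonic measure, as is done for Lyapunov exponents on trees in \cite{ASW}. For $z=E_0+i\eta$ let
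\[
\varpi_z(dE)=\frac1\pi\,\frac{\eta\,dE}{(E-E_0)^2+\eta^2}.
\]
Comparison of the densities gives
\begin{equation}\label{e-harnack}
\varpi_{E_0+i\eta}\le K\,\varpi_{E_0+iK\eta}\qquad(K\ge1).
\end{equation}
If $\Phi\colon\CC_+\to\CC_+$ is analytic, then $\sqrt2\,\re(e^{-i\pi/4}\Phi^{1/2})$ is a positive harmonic majorant of $|\Phi|^{1/2}$. This gives Kolmogorov's inequality
\begin{equation}\label{e-kolmogorov}
\int|\Phi(E)|^{1/2}\,\varpi_z(dE)\le\sqrt2\,|\Phi(z)|^{1/2}.
\end{equation}

\begin{lemma}\label{l-poisson}
The following hold for every configuration $V$ and all $x,y\in\Gamma$.
\begin{enumerate}[\rm(a)]
\item If $M\ge\lambda\int|s-z|^{-1}|\mu_{xy}|(ds)$, for instance if $M=\lambda/\im z$, then
\[
\int\Big|\ln\frac{|g(x,y;E)|}{M}\Big|\,\varpi_z(dE)\le4+\ln\frac{M}{|g(x,y;z)|}.
\]
\item Let $d$ be the distance of $x$ and $y$, let $b\ge\max(1,\|H_\lambda-E_0\|)$ and $T=4b^{d+1}$. For $0<\eta\le T$,
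\[
\int\Big|\ln\frac{|g(x,y;E)|}{\lambda}\Big|\,\varpi_{E_0+i\eta}(dE)\le\frac T\eta\big(5+(d+1)\ln T\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Split $\mu_{xy}$ into its positive and negative parts and apply \eqref{e-kolmogorov} to each. This gives $\int|g/M|^{1/2}d\varpi_z\le2$, hence $\int\ln^+|g/M|\,d\varpi_z\le2$. Moreover $|g|^{1/2}$ has a harmonic majorant, so Jensen's inequality for Hardy spaces yields $\int\ln|g|\,d\varpi_z\ge\ln|g(z)|$. Now use $|\ln t|=2\ln^+t-\ln t$.

(b) Expand the resolvent at $E_0+iT$ in powers of $H_\lambda-E_0$. The $(x,y)$ entry of the $n$-th power vanishes for $n<d$. For $n=d$ its modulus is the number of geodesics from $x$ to $y$. The terms with $n>d$ contribute at most $T^{-d-1}/3$. Thus $|g(x,y;E_0+iT)|\ge\lambda T^{-d-1}/2$. Apply (a) with $M=\lambda/T$, and then \eqref{e-harnack}.
\end{proof}

Call $E\in\RR$ \emph{regular} if the following conditions hold:
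\begin{itemize}
\item almost surely all $g(x,y;E)$ exist and are finite and non-zero;
\item $\EE\big|\ln|g(x,y;E)|\big|<\infty$ for all $x,y$;
\item $\pi\lambda\, n_\lambda(E)=\lim_{\eta\searrow0}\EE\im g(\iota,\iota;E+i\eta)$.
\end{itemize}
By Lemma~\ref{l-poisson}(b) and Fubini's theorem, almost every $E$ is regular.

The dependence of $g$ on a single variable $V_y$ is given by the Schur complement formulae
\begin{equation}\label{e-schur}
g(x,y)=\frac{\psi_y(x)}{V_y-\sigma_y},\qquad
g(x,w)=g^{(y)}(x,w)+\frac{\psi_y(x)\psi_y(w)}{V_y-\sigma_y}.
\end{equation}
Here $\sigma_y=V_y-1/g(y,y)$ and $\psi_y=g(y,\cdot)/g(y,y)$, and $g^{(y)}$ is the rescaled Green function of the restriction of $H_\lambda$ to $\Gamma\setminus\{y\}$, extended by zero. None of $\sigma_y$, $\psi_y$, $g^{(y)}$ depends on $V_y$. For $z\in\CC_+$ we have $\sigma_y\in\CC_+$. At a regular energy all three have finite limits and \eqref{e-schur} holds almost surely.

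For regular $E$ and $f\in\Gamma\setminus\{\iota\}$ define
\[
\ell_E(f)=3-\EE\ln|g(\iota,f;E)| .
\]
The next lemma replaces the factorisation of the Green function along paths in a tree.

\begin{lemma}\label{l-chain}
Let $E$ be regular, $F\subset\Gamma\setminus\{\iota\}$ finite and $\delta>0$. As $n\to\infty$,
\[
\PP\Big(-\ln|g(x_0,x_n;E)|>\sum_{i=1}^n\ell_E(x_{i-1}^{-1}x_i)+\delta n\Big)\longrightarrow0,
\]
uniformly over sequences of distinct points $x_0,\dots,x_n$ with all $x_{i-1}^{-1}x_i\in F$.
\end{lemma}

\begin{proof}
For distinct $x,y,w$, formula \eqref{e-schur} gives
\[
\frac{g(x,y)g(y,w)}{g(x,w)}=\frac1{V_y-\sigma_y}-\frac1{V_y-\sigma'},\qquad
\sigma'=\sigma_y-\frac{\psi_y(x)\psi_y(w)}{g^{(y)}(x,w)} .
\]
The second fraction is absent if $g^{(y)}(x,w)=0$. Since $\sigma_y$ and $\sigma'$ are independent of $V_y$, the modulus of this expression exceeds $T$ with probability at most $4/T$. The expectation of its $\ln^+$ is therefore at most $1+\ln4<3$. With $X(x,y)=-\ln|g(x,y;E)|$ we obtain
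\begin{equation}\label{e-triangle}
X(x,w)\le X(x,y)+X(y,w)+\xi,\qquad \xi\ge0,\quad\EE\,\xi\le3 .
\end{equation}

Fix $L$ and cut the sequence into $J=\lceil n/L\rceil$ pieces of at most $L$ steps, with end points $y_0=x_0,y_1,\dots,y_J=x_n$. Put $Z_j=X(y_{j-1},y_j)$. Repeated use of \eqref{e-triangle} shows that
\[
X(x_0,x_n)\le\sum_{j=1}^JZ_j+\Xi,\qquad
\sum_{j=1}^J\EE Z_j\le\sum_{i=1}^n\ell_E(x_{i-1}^{-1}x_i),
\]
where $\Xi\ge0$ and $\EE\,\Xi\le3J$.

Each $Z_j$ is the translate by $y_{j-1}$ of one of finitely many integrable random variables. Approximate these in $L^1$ by bounded functions of finitely many $V_x$. As the $y_j$ are distinct, each translated approximant is independent of all but a bounded number of the others, so their sum has variance $O(J)$. It follows that $\EE|\sum_j(Z_j-\EE Z_j)|=o(n)$, uniformly in the sequence. By Markov's inequality the probability in the lemma is at most $3/(\delta L)+o(1)$, and $L$ is arbitrary.
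\end{proof}

\section{Abstract bounds on the point spectrum and on the IDS}\label{s-abstract}

Put $Q_x(E)=\int(s-E)^{-2}\mu_{xx}(ds)$. This is the increasing limit of $\|(H_\lambda-E-i\eta)^{-1}\delta_x\|^2$ as $\eta\searrow0$. When it is finite, $g(x,\cdot\,;E)$ is a real vector in $\ell^2(\Gamma)$. Define the non-random Borel set of \emph{localised energies}
\[
\cL=\big\{E\text{ regular}:\ n_\lambda(E)>0\text{ and }\PP(Q_\iota(E)<\infty)>0\big\}.
\]
The following lemma combines the Simon--Wolff criterion \cite{SW} with the zero-one law of \cite{AW16}. We include the short argument.

\begin{lemma}\label{l-SW}
\begin{enumerate}[\rm(a)]
\item Almost surely all eigenvalues of $H_\lambda$ lie in $\cL$. If a Borel set $\cE$ is disjoint from $\cL$ and $dN_\lambda(\cE)>0$, then $H_\lambda$ is delocalised on $\cE$ and $dN^c_\lambda(\cE)=dN_\lambda(\cE)$.
\item Let $E\in\cL$. Then almost surely $Q_x(E)<\infty$ for all $x$. Moreover $\sigma_\iota(E)$ is real and $\PP(|\sigma_\iota(E)|\le1)>0$.
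\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathcal C$ be the set of regular $E$ for which $Q_\iota(E)=\infty$ almost surely. The complement of $\cL\cup\mathcal C$ is $dN_\lambda$-null, so its spectral projection vanishes almost surely. Fix $x$. For almost every $V$ the set $\{E\in\mathcal C:Q_x(E)<\infty\}$ is Lebesgue null. Replace $V_x$ by another value $v$. By the Aronszajn--Donoghue theorem, the atoms in $\mathcal C$ of the new measure $\mu_{xx}$ lie in that null set. By spectral averaging, the null set has $\mu_{xx}$-measure zero for almost every $v$; see \cite{SW} for both facts. Hence there are almost surely no eigenvalues in $\mathcal C$. Finally, the event $\{1_\cE(H_\lambda)\neq0\}$ is $\Gamma$-invariant. It has positive probability if $dN_\lambda(\cE)>0$, and then it has probability one by ergodicity.

(b) Fix $x,y$. For almost every $V$ with $Q_x(E)<\infty$ there is a second value of $V_y$ for which $Q_x(E)<\infty$ too. By \eqref{e-schur}, the difference of the two vectors $g(x,\cdot\,;E+i\eta)$ is a multiple of $\psi_y(\cdot\,;E+i\eta)$, and the coefficient has a non-zero limit. So $\|\psi_y\|$ stays bounded as $\eta\searrow0$, which gives $Q_y(E)<\infty$. The events $\{Q_x(E)<\infty\}$ thus agree up to null sets, and by ergodicity they have probability one. In particular $\sigma_\iota(E)$ is real. Integrating over $V_\iota$ first, we find
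\[
2\lambda\,n_\lambda(E)=\lim_{\eta\searrow0}\EE\,\varpi_{\sigma_\iota(E+i\eta)}([-1,1])\le\PP(|\sigma_\iota(E)|\le1).\qedhere
\]
\end{proof}

Our main tool is an upper bound on the size of $\cL$ in terms of finitely many entries of the Green function.

\begin{proposition}\label{p-upper}
Let $F\subset\Gamma\setminus\{\iota\}$ be finite with $\gr(F)>1$. There is a probability vector $(p_f)_{f\in F}$, depending only on $F$, such that
\begin{equation}\label{e-entropy}
\sum_{f\in F}p_f\,\ell_E(f)\ge\ln\gr(F)\qquad\text{for all }E\in\cL .
\end{equation}
Consequently, suppose that $z\in\CC_+$ and $a,D>0$ satisfy $a\gr(F)>e^3$ and
\begin{equation}\label{e-hypothesis}
\EE\int\ln^-\frac{|g(\iota,f;E)|}{a}\,\varpi_z(dE)\le D\qquad\text{for all }f\in F .
\end{equation}
Then
\[
\varpi_z(\cL)\le\frac{D}{\ln(a\gr(F))-3}.
\]
\end{proposition}

\begin{proof}
Let $\Sigma_n$ be the set of products of $n$ elements of $F$ which are not products of fewer elements. Since $\gr(F)>1$, we have $\limsup_n|\Sigma_n|^{1/n}=\gr(F)$. Choose a word of length $n$ for each $y\in\Sigma_n$. Its partial products are distinct. There are at most $(n+1)^{|F|}$ possible vectors of letter frequencies. Hence, along a subsequence, there are sets $Y_n\subset\Sigma_n$ with $|Y_n|^{1/n}\to\gr(F)$ whose words have a common frequency vector, and these vectors converge. We let $(p_f)$ be the limit.

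Suppose that \eqref{e-entropy} fails at some $E\in\cL$. Choose $\gamma>0$ with
\[
\sum_fp_f\ell_E(f)<\gamma<\ln\gr(F).
\]
All quantities below are evaluated at $E$. We have $|\psi_y(\iota)|=|g(\iota,y)|\,|V_y-\sigma_y|$ and $\PP(|V_y-\sigma_y|<1/n)\le1/n$. So Lemma~\ref{l-chain} gives
\[
\min_{y\in Y_n}\PP\big(|\psi_y(\iota)|\ge e^{-\gamma n}\big)\longrightarrow1 .
\]
By Lemma~\ref{l-SW}(b), the number $\alpha=\PP(|\sigma_y|\le1)$ is positive, and $\|g(\iota,\cdot)\|$ and $\|\psi_y\|$ are almost surely finite. Neither $\alpha$ nor the law of $\|\psi_y\|$ depends on $y$. We can therefore fix $K\ge1$ such that, for large $n$ and all $y\in Y_n$, the event
\[
\Omega_y=\big\{\|g(\iota,\cdot)\|\le K,\ \ \|\psi_y\|\le K,\ \ |\sigma_y|\le1,\ \ |\psi_y(\iota)|\ge e^{-\gamma n}\big\}
\]
has probability at least $\alpha/2$.

Replace $V_y$ by an independent copy $v$. The resulting Green function $g'$ has the same law as $g$. By \eqref{e-schur},
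\[
g'(\iota,y)=\frac{\psi_y(\iota)}{v-\sigma_y},\qquad
g'(\iota,\cdot)=g(\iota,\cdot)+\big(g'(\iota,y)-g(\iota,y)\big)\psi_y .
\]
Put $b=\min(1,|\psi_y(\iota)|)$. On $\Omega_y$ the point $\sigma_y$ lies in $[-1,1]$. Hence the event $b/2\le|v-\sigma_y|\le b$ has conditional probability at least $b/4\ge e^{-\gamma n}/4$. When it occurs, $1\le|g'(\iota,y)|\le2K$, and therefore $\|g'(\iota,\cdot)\|\le K+3K^2\le4K^2$. We have shown that
\[
\PP\big(|g(\iota,y)|\ge1,\ \|g(\iota,\cdot)\|\le4K^2\big)\ge\frac\alpha8\,e^{-\gamma n}\qquad(y\in Y_n).
\]
A vector of norm at most $4K^2$ has at most $16K^4$ entries of modulus at least one. Summing over $y$ gives $\alpha|Y_n|e^{-\gamma n}\le128K^4$, which is false for large $n$. This proves \eqref{e-entropy}.

For the last assertion insert $\ell_E(f)\le3-\ln a+\EE\ln^-(|g(\iota,f;E)|/a)$ into \eqref{e-entropy} and integrate over $\cL$ with respect to $\varpi_z$.
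\end{proof}

It remains to ensure that the complement of $\cL$ carries spectrum. The next proposition is a quantitative variant of Wegner's positivity argument for the density of states \cite{We,HM}.

\begin{proposition}\label{p-lower}
Let $\phi$ be a real unit vector supported in a finite set $\Lambda\subset\Gamma$, and put $\chi=(1-V^2)\phi$. Let $z=E_0+i\eta\in\CC_+$, $0<\tau\le1/4$ and $\beta>0$. Let $\Omega_0$ be an event on which
\[
\Big|\sum_{x\in\Lambda}V_x\Big|\le\tau|\Lambda|,\qquad \eta\,\|(H_\lambda-z)^{-1}\chi\|\ge\beta .
\]
Then every Borel set $\cE\subset\RR$ satisfies
\[
dN_\lambda(\cE)\ge\PP(\Omega_0)\,\frac{\pi\eta\,e^{-4\tau^2|\Lambda|}}{4\lambda\tau|\Lambda|}\,
\Big(\varpi_z(\cE)-\frac2\beta\sqrt{\frac{\eta}{\lambda\tau}}\,\Big).
\]
\end{proposition}

\begin{proof}
Let $V(s)$, $|s|\le\tau$, solve $\dot V_x=1-V_x^2$ for $x\in\Lambda$, with $V(0)=V$ and the other coordinates fixed. Since $\frac d{ds}\ln(1-V_x^2)=-2V_x$, we have $1-V_x(s)^2\ge(1-V_x^2)/2$. Put $\kappa=\lambda\tau/2$. By the Cauchy--Schwarz inequality,
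\begin{equation}\label{e-order}
\pm\lambda\big(V(\pm\tau)-V\big)\ge\kappa\,(1-V^2)1_\Lambda\ge\kappa\,\la\chi,\cdot\ra\chi
\end{equation}
as operators. The Jacobian of $V\mapsto V(s)$ is $\exp\big(-2\int_0^s\sum_{x\in\Lambda}V_x(s')\,ds'\big)$. On $\Omega_0$ it is at least $e^{-4\tau^2|\Lambda|}$.

Fix $\zeta\in\CC_+$. For a selfadjoint operator $W$ on $\ell^2(\Lambda)$ let
\[
\Theta(W)=\im\ln\det\big(1+W(H_\lambda-\zeta)^{-1}\big),
\]
with the continuous branch satisfying $\Theta(0)=0$. Its differential is $\im\Tr[(H_\lambda+W-\zeta)^{-1}dW]$, so $\Theta$ is increasing in $W$. Put $\Phi(\zeta)=\la\chi,(H_\lambda-\zeta)^{-1}\chi\ra$. Then
\[
\Theta(\kappa\la\chi,\cdot\ra\chi)-\Theta(-\kappa\la\chi,\cdot\ra\chi)=\arg\frac{1+\kappa\Phi(\zeta)}{1-\kappa\Phi(\zeta)},
\]
which is at least $\pi/2$ if $\kappa|\Phi(\zeta)|\ge1$. By \eqref{e-order} and differentiation along the flow,
\[
\frac\pi2\,1_{\{\kappa|\Phi(\zeta)|\ge1\}}\le\int_{-\tau}^{\tau}\sum_{x\in\Lambda}\im g_{V(s)}(x,x;\zeta)\,ds ,
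\]
where the subscript indicates the potential. Take the expectation over $\Omega_0$, change variables from $V$ to $V(s)$, and let $\zeta$ tend to $E$ vertically. Fatou's lemma gives, for almost every $E$,
\begin{equation}\label{e-dos}
n_\lambda(E)\ge\frac{e^{-4\tau^2|\Lambda|}}{4\lambda\tau|\Lambda|}\ \PP\big(\Omega_0\cap\{\kappa|\Phi(E)|>1\}\big).
\end{equation}
On $\Omega_0$ we have $|\Phi(z)|\ge\im\Phi(z)\ge\beta^2/\eta$. Applying \eqref{e-kolmogorov} to $-1/\Phi$, we obtain
\[
\varpi_z\{E:\kappa|\Phi(E)|\le1\}\le\frac{\sqrt{2\eta/\kappa}}\beta=\frac2\beta\sqrt{\frac\eta{\lambda\tau}} .
\]
Now integrate \eqref{e-dos} over $\cE$ with respect to $\varpi_z$ and use $dE\ge\pi\eta\,\varpi_z(dE)$.
\end{proof}

\section{Proof of the theorem for groups of exponential growth}\label{s-exponential}

Fix a finite symmetric generating set $S_0\not\ni\iota$ of a group of exponential growth. Let $B(r)$ be its ball of radius $r$ around $\iota$, and put
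\[
N=|B(r)|,\qquad \rho=\lceil\sqrt r\,\rceil .
\]
All asymptotic statements in this section refer to $r\to\infty$. We have $\ln N\sim r\ln\gr(S_0)$. Consequently $r=N^{o(1)}$ and $\gr(S_0)^\rho\le|B(\rho)|=N^{o(1)}$.

We consider symmetric sets $S$ with $S_0\subset S\subset B(r)\setminus\{\iota\}$, and parameters
\begin{equation}\label{e-parameters}
(N/8)^{4/5}\le\lambda\le N,\qquad\eta=\lambda/r,\qquad z=k+i\eta .
\end{equation}
Our estimates are uniform in $S$ and $\lambda$. Put $R=(H_\lambda-z)^{-1}=(\lambda V-i\eta-A)^{-1}$ and $U=(\lambda V-i\eta)^{-1}$. The identity $R=U+UAU+UARAU$ shows that, for $f\ne\iota$,
\begin{equation}\label{e-locator}
|g(\iota,f;z)|\ge\frac{|1_S(f)+h_f|}{2\lambda},\qquad h_f=\la A\delta_\iota,RA\delta_f\ra .
\end{equation}
The term $h_f$ sums over indirect paths and may cancel the direct edge. We will not compute it. It suffices to know that it is insensitive both to the potential and to small changes of $S$.

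\begin{lemma}\label{l-stable}
\begin{enumerate}[\rm(a)]
\item For large $r$, $\PP(|h_f-\EE h_f|>1/8)\le\exp(-N^{1/6})$.
\item If $S$ is changed by at most $2|B(\rho)|$ elements and $\lambda$ by at most $1$, then $h_f$ changes by $o(1)$, uniformly in $V$ and $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\|A\delta_x\|\le\sqrt N$ and $\|R\|\le1/\eta$, so $\|RA\delta_\iota\|\le\sqrt N/\eta$. From $RA=U(A+ARA)$ it follows that every matrix element of $RA$ has modulus at most $(1+N/\eta)/\eta\le2N/\eta^2$. Since
\[
\frac{\partial h_f}{\partial V_w}=-\lambda\,(RA\delta_\iota)(w)\,(RA\delta_f)(w),
\]
the $\ell^2$-norm of the gradient of $h_f$ is at most $2\lambda N^{3/2}/\eta^3\le N^{-1/10+o(1)}$. The uniform law on $[-1,1]$ is a $1$-Lipschitz image of the standard Gaussian law. So the claim follows from Gaussian concentration, applied to the real and imaginary parts. Infinitely many variables cause no difficulty, because $h_f$ is continuous in the product topology.

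(b) The operator $A$ changes by at most $2|B(\rho)|$ in norm, and $\lambda(V-i/r)$ by at most $2$. By the resolvent identity the change of $h_f$ is
\[
O\big(|B(\rho)|\,(\sqrt N/\eta+N/\eta^2)\big)\le N^{-3/10+o(1)}.\qedhere
\]
\end{proof}

Define the set of steps for which there is no cancellation on average,
\[
F(S,\lambda)=\big\{f\in B(r)\setminus\{\iota\}:\ |1_S(f)+\EE h_f|\ge1/4\big\}.
\]
It need not be contained in $S$.

\begin{proposition}\label{p-generators}
Form $S$ by adding to $S_0$ each set $\{f,f^{-1}\}\subset B(r)\setminus(S_0\cup\{\iota\})$ independently with probability $1/2$. With probability tending to one, $|S|\ge N/8$ and, for all $\lambda$ as in \eqref{e-parameters},
\[
\gr\big(F(S,\lambda)\big)\ge\gr(S_0)^{r-2\rho}=N^{1-o(1)} .
\]
\end{proposition}

\begin{proof}
The bound on $|S|$ follows from the law of large numbers. Fix $x\in B(r-\rho)$ and an integer $\lambda$ in the range \eqref{e-parameters}. Condition on the choices for all pairs $\{f,f^{-1}\}$ which do not meet $xB(\rho)$. Let $h_f^0$ be the value of $\EE h_f$ when none of the remaining pairs is added. Here $\EE$ still refers only to the potential.

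There are at least $(|B(\rho)|-|S_0|-1)/2$ remaining pairs. From each of them select an element $f\in xB(\rho)$. At least one of $|h^0_f|$ and $|1+h^0_f|$ is $\ge1/2$. So the events $\{|1_S(f)+h_f^0|\ge1/2\}$ are conditionally independent, and each has probability at least $1/2$. If one of them occurs, Lemma~\ref{l-stable}(b) shows that $f\in F(S,\lambda')$ for all admissible $\lambda'$ with $|\lambda'-\lambda|\le1$.

There are at most $N^2$ choices of $(x,\lambda)$, and $N^22^{-|B(\rho)|/2}\to0$. Hence, with probability tending to one, each of the sets $F=F(S,\lambda')$ meets $xB(\rho)$ for every $x\in B(r-\rho)$. In other words $B(r-\rho)\subset FB(\rho)$. By induction on $n$,
\[
B\big(n(r-2\rho)+\rho\big)\subset F^nB(\rho).
\]
Indeed, multiplying the right side by $B(r-2\rho)$ gives $F^nB(r-\rho)\subset F^{n+1}B(\rho)$. Taking cardinalities and $n$-th roots proves the claim.
\end{proof}

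\begin{proof}[Proof of Theorem~\ref{t-exponential}]
Let $r$ be large and take $S$ as in Proposition~\ref{p-generators}. Every $\lambda\in[k^{4/5},k^{1-\varepsilon}]$ satisfies \eqref{e-parameters}. We verify \eqref{e-hypothesis} for $F=F(S,\lambda)$ and $a=\lambda/\eta=r$.

Let $f\in F$. If $|h_f-\EE h_f|\le1/8$, then $|g(\iota,f;z)|\ge1/(16\lambda)$ by \eqref{e-locator}. In this case Lemma~\ref{l-poisson}(a) with $M=r$ bounds the integral in \eqref{e-hypothesis} by $4+\ln(16r\lambda)$. For all other configurations use Lemma~\ref{l-poisson}(b) with $E_0=k$, $b=2N$ and $d\le r$. It bounds the integral by $e^{O(r^2)}$. By Lemma~\ref{l-stable}(a) these configurations contribute $o(1)$ to the expectation. So we may take $D=(1-\varepsilon+o(1))\ln N$, and Proposition~\ref{p-upper} gives
\[
\varpi_z(\cL)\le1-\varepsilon+o(1).
\]

Now apply Proposition~\ref{p-lower} with $\Lambda=\{\iota\}$, $\phi=\delta_\iota$, $\tau=1/4$ and $\Omega_0=\{|V_\iota|\le1/r\}$. On $\Omega_0$ we have $\|(H_\lambda-\bar z)\delta_\iota\|^2\le2\eta^2+k\le3\eta^2$. Therefore
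\[
\|R\delta_\iota\|\ge\|(H_\lambda-\bar z)\delta_\iota\|^{-1}\ge\frac1{\sqrt3\,\eta},
\]
and $\beta=1/2$ is admissible. Thus every Borel set $\cE$ with $\varpi_z(\cE)>8/\sqrt r$ has $dN_\lambda(\cE)>0$. For large $r$ this applies to $\cE=\RR\setminus\cL$. Lemma~\ref{l-SW}(a) gives assertion (a).

For (b) we use the fractional moment theorem of \cite{AM} in its self-avoiding walk form, see \cite{Sch} and \cite[Chapter~6]{AWbook}. It states that the spectrum is almost surely pure point if, for some $s\in(0,1)$,
\[
k\,\lambda^{-s}\sup_{\sigma\in\CC}\EE|V_\iota-\sigma|^{-s}<1 .
\]
The supremum equals $1/(1-s)$. For $s=1-1/\ln\lambda$ the condition reads $\lambda>ek\ln\lambda$. It holds for $\lambda\ge4k\ln k$ once $k$ is large.
\end{proof}

\section{Estimates for Lamplighter groups}\label{s-lamplighter}

We first study the effect of weak disorder on an eigenvalue $E_0$ of the Laplacian of an arbitrary Cayley graph. Let $P$ be the eigenprojection, $P(x,y)$ its kernel, and $\nu=P(\iota,\iota)$ the jump of $N_\per$ at $E_0$. Since the $V_x$ are independent with mean zero and variance $1/3$, every non-random vector $u$ satisfies
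\begin{equation}\label{e-variance}
\EE\|PVPu\|^2=\frac\nu3\,\|Pu\|^2 .
\end{equation}
For $t>0$ put $R_t=\lambda(H_\lambda-E_0-i\lambda t)^{-1}$. The next lemma does not require $E_0$ to be isolated.

\begin{lemma}\label{l-flat}
Let $\mathcal K\subset\ell^2(\Gamma)$ be compact and $0<t_0\le t_1$. As $\lambda\searrow0$,
\begin{align}
\big|\,t\la u,R_tv\ra-i\la u,Pv\ra\big|&\le t^{-1}\|Pu\|\,\|PVPv\|+o(1),\label{e-flat1}\\
t\,\la u,|R_t|u\ra&\le\|Pu\|^2+o(1),\label{e-flat2}
\end{align}
uniformly in $u,v\in\mathcal K$, in $t\in[t_0,t_1]$ and in the configuration $V$.
\end{lemma}

\begin{proof}
We have $\|R_t\|\le1/t$ and $R_t=(1-R_tV)\,\lambda(H_0-E_0-i\lambda t)^{-1}$. By the spectral theorem and dominated convergence, $\lambda(H_0-E_0-i\lambda t)^{-1}(1-P)\to0$ strongly, uniformly for $t\ge t_0$. Hence $\|R_t(1-P)w\|\to0$, uniformly in $V$, in $t$, and for $w$ in any compact set. As $R_t$ is normal, the same holds for $R_t^*$ and $|R_t|$. This proves \eqref{e-flat2} and shows that $\la u,R_tv\ra=\la Pu,R_tPv\ra+o(1)$.

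From $(H_\lambda-E_0-i\lambda t)Pv=\lambda(V-it)Pv$ we get $tR_tPv=i(Pv-R_tVPv)$. The vectors $VPv$, with $V\in[-1,1]^\Gamma$ and $v\in\mathcal K$, form a compact set. So $R_tVPv=R_tPVPv+o(1)$, and \eqref{e-flat1} follows.
\end{proof}

In the broadened band the entries of $g$ are thus of size $|P(x,y)|/\sqrt\nu$. The gain of $\nu^{-1/2}$ over $|P(x,y)|$ comes from the self-averaging \eqref{e-variance}, and it is what causes delocalisation.

\begin{proposition}\label{p-flat}
For each $c\in(0,1]$ there is a constant $D(c)$ with the following property. Let $F\subset\Gamma\setminus\{\iota\}$ be a finite set with $2\sqrt\nu\gr(F)>e^3$ and $|P(\iota,f)|\ge c\nu$ for all $f\in F$. Then, for all sufficiently small $\lambda$,
\[
\varpi_{E_0+i\lambda\sqrt\nu}(\cL)\le\frac{D(c)}{\ln(2\sqrt\nu\gr(F))-3}.
\]
\end{proposition}

\begin{proof}
Fix $f\in F$. We adapt the distance from the real axis to the configuration, setting
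\[
K=1+\frac{4\|PVP\delta_f\|}{c\nu},\qquad t=K\sqrt\nu,\qquad z=E_0+i\lambda t .
\]
Then $\sqrt\nu\le t\le1+4/c$, and $\EE K\le1+4/c$ by \eqref{e-variance}. Apply Lemma~\ref{l-flat} to $\delta_\iota$ and $\delta_f$. The right side of \eqref{e-flat1} is at most $c\nu/4+o(1)$. For small $\lambda$ and every $V$ we obtain
\[
|g(\iota,f;z)|\ge\frac{c\nu}{2t},\qquad
\lambda\int\frac{|\mu_{\iota f}|(ds)}{|s-z|}\le\frac{2\nu}t=\frac{2\sqrt\nu}K .
\]
Lemma~\ref{l-poisson}(a) with $M=2\sqrt\nu/K$, followed by \eqref{e-harnack}, yields
\[
\int\ln^-\frac{|g(\iota,f;E)|}{2\sqrt\nu}\,\varpi_{E_0+i\lambda\sqrt\nu}(dE)\le K\Big(4+\ln\frac4c\Big)+\ln K .
\]
So \eqref{e-hypothesis} holds with $a=2\sqrt\nu$ and $D(c)=(5+\ln(4/c))(1+4/c)$. Since $\nu\le1$, the hypothesis implies $\gr(F)>1$, and Proposition~\ref{p-upper} applies.
\end{proof}

From now on $\Gamma=\ZZ_m\wr\ZZ$ with the generators \eqref{e-generators}, $E_0=E_{j/q}$ and $\theta=\pi j/q$. For $d\ge1$ let
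\[
F_d=\big\{(\varphi,d):\ \supp\varphi\subset\{1,\dots,d\}\big\}.
\]
Products of $n$ elements of $F_d$ set the lamps in $n$ disjoint blocks, so $\gr(F_d)=m^d$. Since $\sqrt\nu$ is about $m^{-q/2}$, we need $d$ to be well above $q/2$.

\begin{lemma}\label{l-kernel}
There is an absolute constant $c>0$ such that, for all $q$ above an absolute bound, some integer $d\in[3q/4,q)$ satisfies $|P(\iota,f)|\ge c\nu$ for all $f\in F_d$.
\end{lemma}

\begin{proof}
We use the correspondence between Lamplighter walks and percolation \cite{DS,LNW}. A step between the positions $i-1$ and $i$ gives an arbitrary value to lamp $i$. Take the Fourier transform in the lamp variables. Then $A$ becomes a direct integral, over the characters of $\bigoplus_\ZZ\ZZ_m$, of $m$ times the adjacency operator of a subgraph of $\ZZ$. The edge $\{i-1,i\}$ is present exactly when the character is trivial on lamp $i$. Under Haar measure this is bond percolation with parameter $1/m$.

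A given interval of $L-1$ vertices is a cluster with probability $(m-1)^2m^{-L}$. It contributes the eigenvalue $2m\cos\theta$ of $A$ exactly when $q$ divides $L$. The normalised eigenvector is then $\sqrt{2/L}\,\sin(s\theta)$, $1\le s\le L-1$. If $0$ and $d$ belong to the same cluster, the character is trivial on every $\varphi$ supported in $\{1,\dots,d\}$. Hence, for $f\in F_d$,
\begin{gather*}
P(\iota,f)=(m-1)^2\sum_{L=q,2q,\dots}m^{-L}\,c_L(d),\\
c_L(d)=\frac2L\sum_{s=1}^{L-1-d}\sin(s\theta)\sin((s+d)\theta).
\end{gather*}
Here $|c_L(d)|\le c_L(0)=1$, and the same formula with $d=0$ gives $\nu=\nu_q$. It follows that $|P(\iota,f)|\ge\frac\nu2\big(|c_q(d)|-2m^{-q}\big)$. It remains to bound $|c_q(d)|$ below by an absolute constant.

Write $d=q-u$. Since $q\theta\in\pi\ZZ$, we have $|c_q(d)|=|b_u|/q$, where
\[
b_u=2\sum_{s=1}^{u-1}\sin(s\theta)\sin((u-s)\theta)=\sin(u\theta)\cot\theta-u\cos(u\theta).
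\]
Replacing $\theta$ by $\pi-\theta$ does not change $|b_u|$, so assume $\theta\le\pi/2$.

If $j\le16$, take $u=\lfloor q/64\rfloor$. Then $u\theta\le\pi/4$ and $\sin(s\theta)\ge2s/q$ for $s\le u$. Hence $b_u\ge4(u^3-u)/(3q^2)$, which is at least a constant times $q$.

If $j>16$, then $0\le\cot\theta\le q/50$. As $u$ runs through the integers in $[q/8,q/4]$, the angle $u\theta$ travels a distance larger than $\pi$ in steps of at most $\pi/2$. So for one of these integers $|\cos(u\theta)|\ge1/\sqrt2$, and then $|b_u|\ge q/(8\sqrt2)-q/50\ge q/15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-lamplighter}]
Put $\eta=\lambda\sqrt\nu$, $z=E_0+i\eta$ and $\cE=J\setminus\cL$. Take $d$ from Lemma~\ref{l-kernel}. Since $\nu\ge m^{-q}$, for large $q$ we have
\[
\ln\big(2\sqrt\nu\gr(F_d)\big)-3\ge\frac q4\ln m-3\ge\frac q{10}.
\]
Proposition~\ref{p-flat} gives $\varpi_z(\cL)\le10D(c)/q$ for small $\lambda$. On $J$ the density of $\varpi_z$ is at least $1/(\pi|J|)$, which proves the bound on $|\cE|$. As $\varpi_z(J)=1/2$, we may also assume $\varpi_z(\cE)\ge1/4$.

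To bound $dN_\lambda(\cE)$ we use a finitely supported eigenfunction, as in \cite{BW}. Let
\[
\Lambda=\big\{(\varphi,x):\ \supp\varphi\subset\{1,\dots,q\},\ 1\le x\le q-1\big\},\qquad|\Lambda|=(q-1)m^q .
\]
Choose a non-zero function $w\colon\ZZ_m\to\RR$ with sum zero. Let $\phi$ be the unit vector which vanishes outside $\Lambda$ and is proportional to $w(\varphi(1))\,w(\varphi(q))\sin(x\theta)$ on $\Lambda$. Then $A\phi=2m\cos\theta\cdot\phi$. At the positions $1,\dots,q-1$ this is the recursion for the sine. At the positions $0$ and $q$ it holds because $w$ has sum zero. Thus $P\phi=\phi$.

Let $\chi=(1-V^2)\phi$ and $Y=\eta\|(H_\lambda-z)^{-1}\chi\|$, so that $0\le Y\le1$. With $t=\sqrt\nu$, the normality of $R_t$ and \eqref{e-flat1} give
\[
Y=t\|R_t^*\chi\|\ge t\,|\la\chi,R_t\phi\ra|\ge\la\chi,\phi\ra-\frac{\|PV\phi\|}{\sqrt\nu}-o(1).
\]
By \eqref{e-variance}, $\EE Y\ge\frac23-\frac1{\sqrt3}-o(1)\ge\frac1{12}$ for small $\lambda$. Hence $\PP(Y\ge\frac1{24})\ge\frac1{24}$.

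Put $\beta=1/24$, $K_0=384^2$ and $\tau=K_0\sqrt\nu$. Since $m^{-q}\le\nu\le2m^{2-q}$, we have $\tau\le1/4$ for $q\ge q_0$, and
\[
K_0^2(q-1)\le\tau^2|\Lambda|\le2K_0^2m^2q .
\]
By Chebyshev's inequality, $\PP(|\sum_{x\in\Lambda}V_x|>\tau|\Lambda|)\le1/(3\tau^2|\Lambda|)\le1/48$. So Proposition~\ref{p-lower} applies with an event $\Omega_0$ of probability at least $1/48$. The term subtracted there from $\varpi_z(\cE)$ equals $48/\sqrt{K_0}=1/8$. We conclude that
\[
dN_\lambda(\cE)\ge\frac1{384}\cdot\frac{\pi\,e^{-8K_0^2m^2q}}{4K_0\,q\,m^q}\ge e^{-Cm^2q}
\]
with an absolute constant $C$. Lemma~\ref{l-SW}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-vanHove}]
The energies $E_{j/q}$ with $q\ge q_0$ are dense in $[0,4m]$. If one of them lies in $I$, then $J\subset I$ for small $\lambda$, and the first assertion follows from Theorem~\ref{t-lamplighter}.

For small $E$ let $q$ be the least integer larger than $\pi\sqrt{m/E}$. Then $q\ge q_0$ and $E_{1/q}\le m\pi^2/q^2<E$. Hence $N^c_\lambda(E)\ge e^{-Cm^2q}$ for small $\lambda$, which is the lower bound. As $\lambda\searrow0$ the measures $dN_\lambda$ converge weakly to $dN_\per$. Since $N^c_\lambda\le N_\lambda$, this gives $\limsup_{\lambda\searrow0} N^c_\lambda(E)\le N_\per(E)$. The upper bound on $N_\per$ is proved in \cite[Section~6]{AV}.
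\end{proof}

\section{Related models}\label{s-related}

\subsection{Symmetric transition operators and other lamp groups}
Let $\mathcal P$ be the transition operator of a symmetric random walk on $\Gamma$ whose steps form a finite generating set. Let $H_0$ be $1-\mathcal P$ divided by the smallest positive transition probability. Then $H_0$ is real, bounded and $\Gamma$-invariant, and its non-zero off-diagonal entries are at most $-1$. Nothing else about $H_0$ was used in Sections~\ref{s-green} and~\ref{s-abstract} or in Proposition~\ref{p-flat}. These results therefore hold for such operators, with the same constants.

Theorems~\ref{t-lamplighter} and~\ref{t-vanHove} remain valid if $\ZZ_m$ is replaced by any finite group of order $m$, because the Cayley graph for the generators \eqref{e-generators} is the same.

\subsection{Limits of the method}
Proposition~\ref{p-upper} uses the density of the potential to tune a single site into resonance. It does not apply to the percolation Laplacians of \cite{AV}, where the disorder takes two values. It also gives no information on groups of subexponential growth, where $\gr(F)=1$ for every $F$.

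For groups of exponential growth we expect delocalisation at weak disorder on every Cayley graph. We have proved it for the generating sets of Proposition~\ref{p-generators}, in the stated range of $\lambda$, and for the generators \eqref{e-generators}. For other generators the missing ingredient is the estimate \eqref{e-hypothesis} on a finite set $F$ of sufficiently large growth.

\end{document}
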